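\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand\thepart{\Roman{part}}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ov}{ov}\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\fix}{fix}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\End}{End}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
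\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Critical Values for Moduli Spaces of Sheaves]{Critical Values for the Variation of\\ Moduli Spaces of Sheaves on Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let the polarisation of a projective manifold move along a segment, and consider the moduli spaces of sheaves for all multiples of one Chern character together. We determine the real numbers at which these spaces can become empty. They are exactly the left computably enumerable numbers, and each of them occurs on a smooth rational threefold, with no semistable sheaf at the critical value itself. We also show that the optimal Bogomolov--Gieseker-type bound for the third Chern character of stable sheaves on a threefold can be an uncomputable number.
\end{abstract}
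\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X$ be a complex projective manifold and let $H_t=(1-t)H_0+tH_1$, $t\in[0,1]$, be the segment joining two rational ample classes. For a fixed Chern character, the moduli space of $H_t$-semistable sheaves changes at only finitely many values of $t$, and these are algebraic numbers; see \cite{GT17} and \cite[Section 3]{GRT19a}. Greb, Ross and Toma \cite{GRT19a} identify two obstacles to describing the change in dimension at least three: the critical values may be irrational, and semistability may be lost on reaching them.

The classical solutions of the existence problem for stable sheaves, beginning with that of Dr\'ezet and Le Potier \cite{DLP85}, do not fix the rank. They describe which normalised Chern characters occur. Given a rational numerical class $v=(1,v_1,v_2,\dots)$, we therefore say that a sheaf $E$ has \emph{type} $v$ if it is non-zero and torsion-free with $\ch(E)=\rank(E)\,v$. The crudest form of the variation problem is to say for which $t$ there are semistable sheaves of type $v$.

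\begin{definition*}[Critical value]
A number $\alpha\in(0,1)$ is a \emph{critical value} of $(X,H_t,v)$ if a slope semistable sheaf of type $v$ exists for every $t<\alpha$ and for no $t>\alpha$.
\end{definition*}

The two obstacles now become two questions.
\begin{enumerate}
\item (Position of Critical Values) Which real numbers are critical values?
\item (Semi-continuity) Do semistable sheaves of type $v$ still exist at a critical value?
\end{enumerate}
This paper answers both.

\subsection*{Classification of critical values}
A real number is \emph{left computably enumerable}, or \emph{left-c.e.}, if it is the limit of a computable increasing sequence of rationals. All real algebraic numbers are left-c.e., and so is $\pi/4$. So is Chaitin's halting probability, which no algorithm approximates to a prescribed accuracy.

\begin{theorem*}[Classification of critical values, Theorem \ref{thm:main}]
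Every critical value on a projective manifold defined over $\overline{\Q}$ is left-c.e. Conversely, let $\alpha\in(0,1)$ be left-c.e. Then there are a smooth projective rational threefold $X$ defined over $\Q$, rational ample classes $H_0,H_1$ and a type $v$ such that for real $t\in[0,1]$ the following hold.
\begin{enumerate}
\item If $t<\alpha$, there is an $H_t$-slope stable sheaf of type $v$.
\item If $t\ge\alpha$, there is no $H_t$-slope semistable sheaf of type $v$.
\end{enumerate}
\end{theorem*}

Gieseker-semistability, twisted or not, lies between the two notions in the theorem. So in these examples
\[
\{t\in[0,1] : \mathcal M_{H_t}(rv)\neq\emptyset \text{ for some } r\ge1\}=[0,\alpha),
\]
where $\mathcal M_{H_t}(rv)$ is the Gieseker moduli space, and no twisting restores semi-continuity.

\subsection*{Sharp bounds for the third Chern character}
A central problem on threefolds is to bound $\ch_3$ of stable objects in terms of the lower Chern characters, uniformly in the rank; see \cite{BMT14} and, for recent progress, \cite{LLPZ26}. For sheaves, the best possible such bound is
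\[
e_H(v_1,v_2)=\sup\{v_3 : \text{there is an $H$-slope semistable sheaf of type }(1,v_1,v_2,v_3)\}.
\]
On Hirzebruch surfaces, Coskun and Huizenga \cite{CH21} compute the analogous bound for $\ch_2$ to any precision, for every polarisation. On rational threefolds this cannot be done.

\begin{theorem*}[Uncomputable sharp bounds, Theorem \ref{thm:bound}]
In the examples above there is a positive integer $N$ such that
\[
e_{H_t}(v_1,v_2)=v_3+\frac{\alpha-t}{N}\qquad\text{for all }t\in[0,1].
\]
The supremum is approached by slope stable sheaves and is not attained.
\end{theorem*}

\subsection*{Rigidity}
We sketch the argument. In Part \ref{part:sheaves} we prove a sharp inequality for $\ch_2$ on certain threefolds fibred in rational surfaces. In every rank, the sheaves attaining equality come from GIT-semistable configurations of subspaces with prescribed inclusions. Their $\ch_3$ measures the dimension of one further intersection.

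One would like to encode matrices by their graphs, and so write down the relations of an arbitrary algebra. The difficulty is that the moduli spaces are projective. Graphs degenerate to linear relations, and these usually give semistable configurations which come from no representation. In Part \ref{part:rigidity} we exclude the degenerate configurations for a class of groups generated by Heisenberg subgroups. The tool is an estimate for the moment map whose constants do not depend on the dimension. In Part \ref{part:critical} we build groups of this class whose finite-dimensional representations carry the halting computations of a counter machine.

\subsection*{Comparison with earlier work}
For a fixed Chern character, the variation problem in higher dimension is studied in \cite{Sch00,GRT19a,GRT19b}. Our examples use sheaves of unbounded rank, so they are consistent with that theory. Our construction does not depend on it.

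The passage from subspaces to bundles is modelled on Klyachko's description of toric bundles \cite{Kly90}, which Payne \cite{Pay08} combined with von Staudt's constructions. Here there is no group action, and all semistable sheaves have to be controlled. The comparison of two Harder--Narasimhan filtrations in Proposition \ref{prop:bogomolov} follows an idea of Langer \cite{Lan04}. K\"uhne and Yashfe \cite{KY22} proved undecidability for subspace arrangements on which open as well as closed conditions may be imposed; for us the only open condition is semistability. Lemma \ref{lem:heisenberg} is a non-linear version of the angle criterion for property (T) from \cite{DJ02,EJ10,Kas11}, and our generators for Steinberg groups are those used in \cite{EJ10,Kas11}. Simulating counter machines in finitely presented algebras is a classical technique \cite{KS95}. In form, our classification resembles the Hochman--Meyerovitch theorem on entropies of subshifts \cite{HM10}.

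From now on, (semi)stability of a sheaf means slope (semi)stability.

\part{From Subspaces to Sheaves}\label{part:sheaves}

\section{Systems of subspaces}

\begin{definition}[System]
A \emph{system} consists of finitely many of each of the following.
\begin{enumerate}
\item \emph{Unknowns} $W_j$, each with a finite set $\Omega_j$, a number $d_j\in\Q_{\ge0}$ and a \emph{weight} $w_j(t)$. The weights are positive affine functions on $[0,1]$ with rational coefficients. All but one are constant, and that one satisfies $\max w_j<3\min w_j$.
\item \emph{Conditions} $\phi(W_j)\subset W_{j'}$, where $\phi\colon\Q^{\Omega_j}\to\Q^{\Omega_{j'}}$ is linear.
\item \emph{Tests}, each consisting of an unknown $W_j$ and finitely many linear maps $\phi\colon\Q^{\Omega_j}\to\Q^{\Omega_{j'}}$. A test may be repeated.
\end{enumerate}
A \emph{solution} on a complex vector space $V$ with $0<\dim V<\infty$ is a collection of subspaces $W_j\subset V^{\Omega_j}$ of dimension $d_j\dim V$ that satisfy the conditions. Its \emph{overlap} is
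\[
\ov=\frac1{\dim V}\sum_{\text{tests}}\dim\{x\in W_j:\phi(x)\in W_{j'}\text{ for all $\phi$ in the test}\}.
\]
The \emph{excess} of a subspace $V'\subset V$ is
\[
\ex_t(V')=\sum\nolimits_j w_j(t)\bigl(\dim(W_j\cap V'^{\,\Omega_j})-d_j\dim V'\bigr).
\]
The solution is \emph{$t$-semistable} if $\ex_t(V')\le0$ for all $0\ne V'\ne V$, and \emph{$t$-stable} if these inequalities are strict.
\end{definition}

Using an unknown with $d_j=0$, we can impose or test linear equations. An \emph{incidence system} is one in which each $\Omega_j$ is a point, each $\phi$ is the identity, and there is a single test, so that $\ov=\dim(W_a\cap W_b)/\dim V$. We require that $a\ne b$ and that no condition links $W_a$ with $W_b$.

\begin{proposition}[Reduction to incidence systems]\label{prop:incidence}
For every system there are an incidence system and an integer $N$ with the following property. For all $t$, the $t$-(semi)stable solutions of the two systems correspond, up to isomorphism. The correspondence multiplies the dimension by $N$ and divides the overlap by $N$.
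\end{proposition}

\begin{proof}
We may add an unknown that is forced to be a direct sum of given unknowns. We give it a small constant weight and subtract this from the weight of each summand, so that excesses do not change. Hence we may assume that there is one test, consisting of one map, and that no map has the same source and target.

Embed $\bigoplus_j\Q^{\Omega_j}$ in $\Q^N$ with $N\ge3$. For each $\phi$ put $G_\phi=\{x-\phi(x)\}\subset\Q^N$. Let $e_1,\dots,e_N$ be the standard basis and $e_0=-\sum e_i$. By von Staudt's constructions, the subspaces $\Q^{\Omega_j}$ and $G_\phi$ arise from the lines $\Q e_0,\dots,\Q e_N$ by finitely many sums and intersections. The new system asks for the following subspaces of a space $U$.
\begin{itemize}
\item Subspaces $U_0,\dots,U_N$ of dimension $\dim U/N$ and weight $1$, attached to these lines.
\item A subspace $U_I$ of dimension $\dim I\dim U/N$ for each further $I\subset\Q^N$ in the construction. If $I$ is the sum of $I'$ and $I''$, it contains $U_{I'}$ and $U_{I''}$. If $I$ is their intersection, it is contained in both.
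\item Subspaces $W_j\subset U_{\Q^{\Omega_j}}$ of dimension $d_j\dim U/N$.
\item For each $\phi$, a subspace $W_\phi$ containing $W_{j'}$ and $U_{G_\phi}$, whose dimension is the sum of theirs.
\end{itemize}
If $\phi$ is a condition we impose $W_j\subset W_\phi$. If $\phi$ is the test we test $W_j\cap W_\phi$. Give each $W_\phi$ a small constant part of the weight of $W_{j'}$, and give the $U_I$ constant weights. Then multiply all weights except those of $U_0,\dots,U_N$ by a rational $\eta>0$, so small that their sum is at most $\epsilon=1/(2N^2)$.

In a semistable solution, any $N$ of the $U_i$ are independent. Otherwise let $K\neq0$ be the space of relations between them, let $K_i\subset U_i$ be its projections, and put $\kappa=\sum\dim K_i$. Then $U'=\sum K_i$ has dimension at most $\kappa-\dim K\le(1-1/N)\kappa$. Semistability gives $\kappa\le(1+1/N+\epsilon)\dim U'<\kappa$, which is absurd. So we may write $U=V\otimes\C^N$ and $U_i=V\otimes e_i$. The inclusions and dimensions now force $U_I=V\otimes I$ and $W_\phi=W_{j'}\oplus(V\otimes G_\phi)$. For $x\in W_j$ we have $x\in W_\phi$ if and only if $\phi(x)\in W_{j'}$. Thus we get a solution of the original system on $V$. It is (semi)stable if the given solution is, because $\ex_t(V'\otimes\C^N)=\eta\ex_t(V')$.

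Conversely, start with a (semi)stable solution on $V$ and let $U'\subset V\otimes\C^N$. Put $V_i'=\{x: x\otimes e_i\in U'\}$, $V'=\bigcap V_i'$ and $e=\dim U'-N\dim V'\ge0$. The kernel of $\bigoplus V_i'\to U'$ is a copy of $V'$. Hence $\sum\dim V_i'\le(1+1/N)\dim U'-e/N$, and
\[
\ex_t(U')\le -e/N+\epsilon e+\eta\ex_t(V').
\]
So the new solution is (semi)stable.
\end{proof}

\section{The threefold}

\begin{theorem}[Realisation by sheaves]\label{thm:threefold}
Consider an incidence system that has a solution. There are a smooth projective rational threefold $X$ over $\Q$, rational ample classes $H_0,H_1$, rational classes $v_1,v_2$ and a number $c\in\Q$ such that for all $t\in[0,1]$ the following hold.
\begin{enumerate}
\item If there is an $H_t$-semistable sheaf of type $(1,v_1,v_2,v_3)$, then there is a $t$-semistable solution with $v_3\le c+\ov$.
\item Given a $t$-stable solution of dimension $r$ and an integer $n\ge0$, there is an $H_t$-stable sheaf of rank $r$ and type $(1,v_1,v_2,c+\ov-n/r)$.
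\end{enumerate}
\end{theorem}

Number the unknowns so that $d_1\le\dots\le d_k\le1$. Call $i$ and $j$ \emph{adjacent} if a condition links them. The conditions then say precisely that $W_i\subset W_j$ for adjacent $i<j$.

\subsection{Construction}
Take $k$ general lines $\ell_i\subset\PP^2$ over $\Q$. Let $S$ be the blow-up of the points $\ell_i\cap\ell_j$ for non-adjacent $i\neq j$, and of one further general point on each $\ell_i$. Write $N_{ij}$ and $N_i$ for the exceptional curves, $C_i$ for the strict transform of $\ell_i$, and $h$ for the class of a line. Consider
\[
B_t=h-\delta\sum\nolimits_{\{i,j\}\ne\{a,b\}}N_{ij}-\sum\nolimits_i\tau_i(t)N_i .
\]
We choose $\delta$ and the affine functions $\tau_i$ rational and positive, with the subtracted coefficients summing to less than $1$. We can arrange that
\[
c_i\,B_t\cdot C_i=w_i(t)
\]
for distinct positive rationals $c_i$. Indeed, take $\delta$ small. For the varying weight let $B_t\cdot C_i=0.9\,w_i(t)/\max w_i$, so that $0<\tau_i<0.7$. Take the other $\tau_i$ to be small general constants. The class $B_t$ is the pull-back of an ample class under the contraction of $N_{ab}$, and $K_S\cdot B_t<0$.

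Let $X$ be obtained from $S\times\PP^1$ by blowing up the strict transforms of the curves $C_i\times\{0\}$ one after another, in order of decreasing $c_i$. Let $f$ denote both the projection $X\to\PP^1$ and the class of a fibre, and let $z$ be the coordinate on $\PP^1$. The fibre over $0$ is a reduced simple normal crossing divisor
\[
Z=D_0+D_1+\dots+D_k,
\]
where $D_0\cong S$ and $D_i$ is the exceptional divisor over $C_i$. We have $D_0\cap D_i=C_i$. For distinct $i,j\geq1$, the divisors $D_i$ and $D_j$ meet if and only if $i$ and $j$ are adjacent.

Put $\Gamma=N_{ab}\subset D_0$. This curve meets $D_a$ and $D_b$ once each and meets no other $D_i$ with $i\ge 1$. Its normal bundle is $\cO(-1)\oplus\cO(-2)$.

\begin{lemma}\label{lem:classes}
There are classes $L',H'$, affine in $t$ and rational for rational $t$, with the following properties.
\begin{enumerate}
\item $H'$ is ample, $L'$ is nef, and $\Gamma$ is the only curve of $L'$-degree zero.
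\item On a general fibre both restrict to the same ample class $A$, and $K_S\cdot A<0$.
\item $H'^2\cdot D_i=2\epsilon\,w_i(t)$ for $i\ge1$, with a constant $\epsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small rational $\epsilon>0$ and large $m_0\in\Z$ put $A=B_t+2\epsilon\sum c_iC_i$ and
\[
L'=A-2\epsilon\sum c_iD_i+m_0f,\qquad H'=A-\epsilon\sum c_iD_i+m_0f .
\]
By the order of the blow-ups, $-\sum c_iD_i$ is ample over $S\times\PP^1$. Hence both classes are ample on $D_i$ for $i\ge1$. On $D_0$ they restrict to $B_t$ and to the ample class $B_t+\epsilon\sum c_iC_i$. So $H'$ is $f$-ample, and is ample for large $m_0$. Moreover $L'$ is then the sum of an ample class and an effective divisor supported on $Z$. This gives (1) and (2).

Next, $H'^2\cdot D_i=2\epsilon c_iB_t\cdot C_i+\epsilon^2q_i$, where $q_i\in\Q$ does not depend on $B_t$ or $\epsilon$. Adding $\epsilon q_i/(2c_i)$ to $\tau_i$ gives (3).
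\end{proof}

Put $L=L'+mf$ and $H=H_t=H'+mf$ for a large integer $m$. The lemma also holds for $L$ and $H$. All constants below are independent of $m$ and of the rank, and by compactness they are uniform in $t$.

\subsection{Generically trivial sheaves}
We have $N^1(X)_\R=N^1(S)_\R\oplus\bigoplus_{i\ge0}\R D_i$. Let $\lambda$ be the linear form that vanishes on $N^1(S)_\R$ and satisfies
\[
\lambda(D_i)=-\tfrac12L\cdot D_i^2-\sum\nolimits_{j<i}L\cdot D_i\cdot D_j .
\]
It does not depend on $m$, and $\lambda(f)=-\frac12L\cdot Z^2=0$. The function
\[
\psi(E)=L\cdot\ch_2(E)-\lambda(c_1(E))
\]
is additive. It vanishes on pull-backs from $\PP^1$ and on the sheaves $\cO_{D_i}(-\sum_{j<i}D_j)$.

Let $\cU$ be a vector bundle on $\PP^1$ with fibre $U$ at $0$. Let $W_i\subset U$ be subspaces with $W_0=0$ and $W_i\subset W_j$ for adjacent $i<j$. Define
\[
E(\cU,W)=\{s\in f^*\cU(Z): (zs)|_{D_i}\text{ takes values in $W_i$ for all }i\}.
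\]
The subspaces attached to the components through any point form a chain. So $E(\cU,W)$ is locally a direct sum of line bundles. Filtering $E(\cU,W)/f^*\cU$ by vanishing on $D_0,D_1,\dots$ in turn gives the factors $W_i\otimes\cO_{D_i}(-\sum_{j<i}D_j)$. In particular $\psi(E(\cU,W))=0$. We write $E_W$ when $\cU$ is trivial. A subscript $\eta$ denotes restriction to the generic fibre of $f$.

\begin{lemma}\label{lem:local}
Let $E$ be torsion-free with $E_\eta$ trivial. Then $\psi(E)\le0$. If equality holds, then $E^{\vee\vee}=E(\cU,W)$ for some $\cU,W$, and $E^{\vee\vee}/E$ is supported on $\Gamma$ and finitely many points.
\end{lemma}

\begin{proof}
The difference $\psi(E^{\vee\vee})-\psi(E)$ is the $L$-degree of the one-cycle of $E^{\vee\vee}/E$. So we may assume that $E$ is reflexive. Put $\cU=f_*E$. Then $f^*\cU\subset E$, and the quotient is supported on finitely many fibres. We treat $Z$. The other fibres are irreducible, and are handled exactly as the component $D_0$ is below.

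Filtering by the order of the pole gives sheaves $U\otimes\cO_Z\supset Q_1\supset Q_2\supset\cdots$, where $Q_n$ is the image of $z^nE\cap f^*\cU$. Filter $Q_n$ by vanishing on $D_0,D_1,\dots$. The factors have the form $Q_{n,i}(-\sum_{j<i}D_j)$ with $Q_{n,i}\subset U\otimes\cO_{D_i}$. The value of $\psi$ on such a factor is $L\cdot c_1(Q_{n,i})$, computed on $D_i$. The non-zero Pl\"ucker coordinates of $Q_{n,i}$ define effective divisors of class $-c_1(Q_{n,i})$. Hence $\psi(E)\le0$.

If equality holds, these divisors are supported on $\Gamma$, so the Pl\"ucker coordinates are proportional. Thus $Q_{n,i}=W_{n,i}\otimes\cO_{D_i}$ away from $\Gamma$ and a finite set, for some $W_{n,i}\subset U$. Let $i<j$ and work at a general point of $D_i\cap D_j$. Any $u\in W_{n,i}$ is the restriction to $D_i$ of a section of $Q_n$, and on $D_j$ this section takes values in $W_{n,j}$. So $W_{n,i}\subset W_{n,j}$.

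In particular, if $u\in W_{1,0}$, then $u/z$ is a section of $E$ at the generic point of every $D_i$. By reflexivity it is a section near $Z$. As $\cU=f_*E$, we get $W_{1,0}=0$.

Finally let $u\in W_{2,i}$ with $i\geq 1$. At a general point of $C_i$ write $z=xy$, where $D_i=\{x=0\}$ and $D_0=\{y=0\}$. Then $yu\in Q_2$, so $(yu+zg)/z^2\in E$ for some section $g$ of $f^*\cU$. Multiplying by $x$ gives $(u+xg)/z\in E$. As $W_{1,0}=0$, the section $u+xg$ vanishes on $D_0$, so $u=0$. Therefore $Q_2=0$. The reflexive sheaves $E$ and $E(\cU,W_{1,\bullet})$ now agree in codimension one, so they are equal.
\end{proof}

\subsection{A sharp Bogomolov inequality}
For a torsion-free sheaf of rank $r$ put $\nu=c_1/r$ and $\Delta=\frac12\nu^2-\ch_2/r$. We use Bogomolov's inequality in the following form \cite[Theorem 3.2]{Lan04}. Let $P_1,P_2$ be rational nef classes on $X$ with $P_1P_2\not\equiv0$. Then a sheaf that is semistable for the curve class $P_1P_2$ satisfies $\Delta\cdot P_1\ge0$ and $\Delta\cdot P_2\ge0$.

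\begin{proposition}\label{prop:bogomolov}
For $m\gg0$ the following holds in every rank. Let $E$ be $H$-semistable with $c_1(E)$ in the span of the $D_i$. Then $\psi(E)\le0$, and equality implies that $E_\eta$ is trivial.
\end{proposition}

\begin{proof}
For a torsion-free sheaf $G$, let $\nu_S$ be the restriction of $\nu$ to a general fibre, and put
\[
x=H^2\cdot\nu,\qquad y=\frac{A\cdot\nu_S}{A^2},\qquad \Phi(G)=\frac{\psi(G)}{\rank G}-xy .
\]
By the Hodge index theorem, $\|\xi\|^2=2(A\cdot\xi)^2/A^2-\frac12\xi^2$ is positive definite on $N^1(S)_\R$. Expanding in $m$ gives
\begin{equation}\label{eq:Phi}
\Phi(G)=-m\bigl(\Delta\cdot f+\|\nu_S\|^2\bigr)-\Delta\cdot L'+Q(\nu),
\end{equation}
where $Q(\nu)=\frac12L'\cdot\nu^2-(H'^2\cdot\nu)y-\lambda(\nu)$. We have $Q(\nu+f)=Q(\nu)$. Also
\[
L'\cdot\Bigl(\sum z_iD_i\Bigr)^2=-\sum\nolimits_{i<j}(z_i-z_j)^2\,L'\cdot D_i\cdot D_j
\]
is negative definite modulo $f$. Hence $Q(\nu)\le C(1+\|\nu_S\|^2)$ for a constant $C$.

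We claim that $\Phi(G)<0$ if $G_\eta$ is $A$-stable and not isomorphic to $\cO$. Bogomolov's inequality gives $\Delta\cdot f\ge0$ and $\Delta\cdot L'\ge0$. (For irrational $t$, use that $G_\eta$ stays stable for nearby rational $t$.) By \eqref{eq:Phi} it suffices to bound $\Delta\cdot f+\|\nu_S\|^2$ from below by a positive constant. Suppose that it is small. Since $\chi(\cO_S)=1$, Riemann--Roch gives $\chi(\cO,G_\eta)>0$ and $\chi(G_\eta,\cO)>0$. The two $\mathrm{Ext}^2$ groups vanish by Serre duality and stability, as $K_S\cdot A<0$. So there are non-zero maps $\cO\to G_\eta$ and $G_\eta\to\cO$. Stability then forces $G_\eta\cong\cO$. This proves the claim. If $G_\eta\cong\cO$, then $\Phi(G)=\psi(G)\le0$ by Lemma \ref{lem:local}.

Now filter $E$ by saturated subsheaves so that the factors $G_j$ have $A$-stable generic fibres and $y_1\ge y_2\ge\cdots$. Let $r_j=\rank G_j$. Since $\sum r_jy_j=0$, we have
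\[
\psi(E)=\sum r_j\Phi(G_j)+\sum r_j\bigl(x_j-x(E)\bigr)y_j .
\]
By $H$-semistability, the partial sums of $r_j(x_j-x(E))$ are at most zero, and the full sum is zero. Summation by parts shows that the last term is at most zero. So $\psi(E)\le0$, and equality forces $G_{j,\eta}\cong\cO$ for all $j$. In that case $E_\eta$ is trivial, because $H^1(S,\cO_S)=0$.
\end{proof}

\begin{lemma}\label{lem:stability}
For $m\gg0$ the following holds for every solution $W$. If $E_W$ is $H_t$-semistable, then $W$ is $t$-semistable. If $W$ is $t$-stable, then $E_W$ is $H_t$-stable.
\end{lemma}

\begin{proof}
Rescale the weights so that $w_i=H^2\cdot D_i$. Then $E_W$ has slope $\mu=\sum w_id_i\ge0$. The first statement follows by considering the subsheaves $E_{W\cap U'}$ for $U'\subset U$.

Suppose that $W$ is stable, and let $F\subset E_W$ be saturated of rank $s$, with $0<s<\dim U$. Put $F'=F\cap(U\otimes\cO_X)$. It is saturated in $U\otimes\cO_X$, and $c_1(F')=-M$ with $M$ effective or zero. Let $e=M\cdot f\cdot h$.

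Let $Y\subset X$ be the preimage of a general line in $\PP^2$. On the generic fibre of $Y\to\PP^1$, which is a line, $F'$ is a subbundle of degree $-e$ of a trivial bundle. So it contains a trivial subbundle of rank at least $s-e$. Let $U'\subset U$ be the limit at $z=0$ of the largest one. Then $s-e\le\dim U'\le s$, and $U'$ lies in the fibre of $F'$ at a general point of each curve $Y\cap D_i$. Hence the rank of $F/F'$ along $D_i$ is at most $\dim(W_i\cap U')+e$. Therefore
\[
H^2\cdot c_1(F)\le -H^2\cdot M+e\sum w_i+\mu\dim U'+\ex_t(U').
\]
Choose $c'>0$ with $A-c'h$ nef. Then $H^2\cdot M\ge2mc'e$. For large $m$ the right hand side is thus less than $\mu s$ if $e>0$. If $e=0$, then $\dim U'=s$, and the same holds by stability of $W$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:threefold}}
For every solution $W$, the bundle $E_W$ has type
\[
u=1+\sum\nolimits_id_i\ch\bigl(\cO_{D_i}(-\textstyle\sum_{j<i}D_j)\bigr).
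\]
Put $v_1=u_1$ and $v_2=u_2-(1-d_a)[\Gamma]$.

Let $E$ be $H$-semistable of rank $r$ and type $(1,v_1,v_2,v_3)$. As $L\cdot\Gamma=0$, we have $\psi(E)=0$. By Proposition \ref{prop:bogomolov} and Lemma \ref{lem:local}, $E^{\vee\vee}=E(\cU,W)$. Comparing first Chern classes gives $\deg\cU=0$ and $\dim W_i=rd_i$. The slope $\sum d_iH^2\cdot D_i$ of $E$ is less than $H^2\cdot f$. So $\cU$ has no summand of positive degree, and is trivial. Thus $E^{\vee\vee}=E_W$, and $W$ is $t$-semistable by Lemma \ref{lem:stability}. The quotient $T=E_W/E$ is supported on $\Gamma$ and finitely many points, and has multiplicity $q=r(1-d_a)$ along $\Gamma$.

A basis of $U$ adapted to $W_a$ and $W_b$ gives
\[
E_W|_\Gamma=\cO^{n_0}\oplus\cO(1)^{n_1}\oplus\cO(2)^{n_2},\qquad n_0=r(1-d_a-d_b+\ov),
\]
with $n_0\le q\le n_0+n_1$. The factors of the $\mathcal I_\Gamma$-adic filtration of $T$ are quotients of the bundles $E_W|_\Gamma\otimes\mathrm{Sym}^lN_\Gamma^\vee$, $l\ge0$. All summands of these bundles have positive degree, except for $n_0$ copies of $\cO$. Hence
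\[
\chi(T)\ge2q-n_0 .
\]
Equality holds for the quotient $T=\cO_\Gamma^{n_0}\oplus\cO_\Gamma(1)^{q-n_0}$. By Riemann--Roch the inequality reads $v_3\le c+\ov$, with $c\in\Q$ independent of $E$. This proves (1). For (2), take the kernel of the map from $E_W$ onto the sum of this last quotient and $n$ skyscraper sheaves at general points. It is stable by Lemma \ref{lem:stability}.\qed

\part{Rigidity}\label{part:rigidity}

\section{Balanced solutions}

Give each $\Omega_j$ a probability measure $(\pi_\omega)$ of full support. It is uniform unless we say otherwise. A Hermitian metric on $V$ then induces one on each unknown $W$. The coordinate maps $C_\omega\colon W\to V$ satisfy $\sum\pi_\omega C_\omega^*C_\omega=1$. We call the operators $C_\omega C_\omega^*$ on $V$ the \emph{blocks} of $W$, and put
\[
a_W=\sum\nolimits_\omega\pi_\omega C_\omega C_\omega^* .
\]
This is the partial trace of the orthogonal projection onto $W$. A solution is \emph{balanced} if
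\begin{equation}\label{eq:balanced}
\sum\nolimits_jw_j(t)\,(a_{W_j}-d_j)=0 .
\end{equation}
For rational $t$, the Kempf--Ness theorem for a product of Grassmannians says the following \cite{KN79,Hu05}. The closure of the $\mathrm{GL}(V)$-orbit of a semistable solution contains a balanced solution. A balanced solution is semistable, and it is stable unless it splits as a direct sum.

Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the Hilbert--Schmidt norm and inner product on operators.

\subsection{Heisenberg unknowns}
Fix $s\ge1$ and a prime
\begin{equation}\label{eq:p}
p\ge2^{14}(s+1)^{20}.
\end{equation}
Let $\mathsf H=\langle\mathsf x,\mathsf y\rangle$ be the Heisenberg group of order $p^3$ and exponent $p$. To a list $g_1,g_2,\dots$ of at most $s$ letters we attach the following \emph{Heisenberg unknowns}, all of dimension $\dim V$.
\begin{itemize}
\item For each $i$, a translation invariant subspace $W_i\subset V^{\Z/p}$.
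\item For $i<j$, a subspace $W_{ij}\subset V^{\mathsf H}$ invariant under right translations. Restriction to $\langle\mathsf x\rangle$ must map it into $W_i$, and restriction to $\langle\mathsf y\rangle$ must map it into $W_j$.
\end{itemize}
The example to have in mind is the space of functions $g\mapsto\rho(g)x$, $x\in V$, for a representation $\rho$.

Let $C_i\colon W_i\to V$ and $C_{ij}\colon W_{ij}\to V$ be evaluation at the identity. Translations are unitary, so $a_i:=a_{W_i}=C_iC_i^*$ and $a_{ij}:=a_{W_{ij}}=C_{ij}C_{ij}^*$. Both have trace $\dim V$. For a map $C$ between spaces of equal dimension we have $\|CC^*-1\|=\|C^*C-1\|$, and we use this without comment. Put
\[
\delta^2=\sum\nolimits_i\|a_i-1\|^2 .
\]

\begin{lemma}[Non-linear angle estimate]\label{lem:heisenberg}
Suppose that $a_i\le s+1$ for all $i$. Then
\[
\|a_{ij}-1\|\le8(s+1)^4\delta\qquad\text{and}\qquad\Bigl\|\sum\nolimits_i(a_i-1)\Bigr\|^2\ge\tfrac12\delta^2 .
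\]
\end{lemma}

\begin{proof}
Put $\Sigma=s+1$ and fix $i<j$. Let $B_i\colon W_{ij}\to W_i$ and $B_j\colon W_{ij}\to W_j$ be the restriction maps, so that $C_{ij}=C_iB_i=C_jB_j$. Put $c=C_{ij}^*C_{ij}$. Let $\EE_i$, $\EE_j$ and $\EE$ be the operators on $\End(W_{ij})$ that average over conjugation by $\langle\mathsf x\rangle$, $\langle\mathsf y\rangle$ and $\mathsf H$. By the definition of the metrics,
\[
B_i^*B_i=\EE_ic,\qquad B_j^*B_j=\EE_jc,\qquad \EE c=1 .
\]

We first bound $c$. We have $c=B_i^*C_i^*C_iB_i\le\Sigma\,\EE_ic$, and likewise for $j$. Each element of $\mathsf H$ has at most $2p$ expressions as $\mathsf x^{k_1}\mathsf y^{k_2}\mathsf x^{k_3}\mathsf y^{k_4}$, since it prescribes $k_1+k_3$, $k_2+k_4$ and $k_2k_3$. Therefore
\[
c\le\Sigma^4\,\EE_i\EE_j\EE_i\EE_jc\le2\Sigma^4\,\EE c=2\Sigma^4 .
\]
It follows that $B_i^*B_i\le2\Sigma^4$. So $\|c-\EE_ic\|=\|B_i^*(C_i^*C_i-1)B_i\|\le2\Sigma^4\delta$, and likewise for $j$.

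On a non-trivial character of $\mathsf H$, the product of the two averaging operators vanishes. In a $p$-dimensional irreducible representation, unit vectors fixed by $\mathsf x$ and by $\mathsf y$ have inner product of modulus $p^{-1/2}$. Since $c_0=c-1$ satisfies $\EE c_0=0$, we get $\|\EE_i\EE_jc_0\|\le p^{-1/2}\|c_0\|$. Hence
\[
\tfrac12\|c_0\|\le\|c_0-\EE_i\EE_jc_0\|\le\|c-\EE_ic\|+\|c-\EE_jc\|\le4\Sigma^4\delta .
\]
This is the first statement.

Next, $\tr(B_iB_j^*C_j^*C_i)=\tr c=\dim V$. Therefore
\[
0\le\|C_j^*C_i-B_jB_i^*\|^2=\langle a_i-1,a_j-1\rangle+\langle\EE_ic_0,\EE_jc_0\rangle .
\]
So $\langle a_i-1,a_j-1\rangle\ge-64\Sigma^8p^{-1/2}\delta^2$. Summing over $i\ne j$ and using \eqref{eq:p} gives the second statement.
\end{proof}

\subsection{Chains and witnesses}
Words are non-empty and contain no inverses; we use $g^p$ for $1$ and $g^{p-1}$ for $g^{-1}$. A \emph{chain} along a word $g_{i_l}\cdots g_{i_1}$ is a tuple $(\phi_1,\dots,\phi_l)$ with $\phi_n\in W_{i_n}$ and $\phi_{n+1}(0)=\phi_n(1)$. It \emph{starts} at $\phi_1(0)$ and \emph{ends} at $\phi_l(1)$.

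Let $W\subset V^\Omega$ be an unknown and let $x=(x_\omega)_{\omega\in\Omega}$ be a tuple of words. The \emph{witness} $W^x$ is a new unknown of the same dimension as $W$. Its elements must be tuples of chains, one along each $x_\omega$, such that the tuple of starts and the tuple of ends both lie in $W$. The coordinates of the chain along $x_\omega$ receive total measure $\pi_\omega$.

Write $C_i=U_i|C_i|$ with $U_i$ unitary. Let $u_i$ be the unitary on $V$ that corresponds under $U_i$ to translation by $1$ on $W_i$. For a word $x$, let $x(u)$ be the corresponding product of the $u_i$. We write $O(\delta)$ for an operator of Hilbert--Schmidt norm at most $C\delta$, where $C$ depends neither on the solution nor on the weights. Here $\delta$ is formed from all the letters that occur.

\begin{lemma}\label{lem:witness}
Let $b_\omega$ be the blocks of $W$.
\begin{enumerate}
\item $b_\omega=x_\omega(u)\,b_\omega\,x_\omega(u)^*+O(\delta)$.
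\item Each block of $W^x$ on the chain along $x_\omega$ equals $y(u)\,b_\omega\,y(u)^*+O(\delta)$ for a word $y$ that does not depend on the solution.
\item For any operator $b$ on $V$ we have $|\langle a_i-1,b\rangle|\le p\,\delta\,\|[u_i,b]\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|C_i-U_i\|\le\delta$. So the $n$th coordinate map of $W_i$ is $u_i^nC_i+O(\delta)$. Let $P,T\colon W^x\to W$ be the start and end maps. All maps involved have bounded operator norm. Going along the chains, each coordinate map of $W^x$ equals $y(u)C_\omega P+O(\delta)$ for some word $y$. In particular
\[
C_\omega T=x_\omega(u)C_\omega P+O(\delta).
\]
By the choice of measure, $1=P^*(\sum\pi_\omega C_\omega^*C_\omega)P+O(\delta)=P^*P+O(\delta)$. The display then gives $T^*T=1+O(\delta)$. As the dimensions agree, $PP^*$ and $TT^*$ are also $1+O(\delta)$. This gives (1) and (2).

The conjugates of $C_i^*C_i$ by translations average to $1$. So the conjugates of $a_i$ by the powers of $u_i$ average to $1$. We may therefore subtract from $b$ the average of its conjugates, and (3) follows.
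\end{proof}

\section{From representations to systems}

The dependence on $t$ will come from a system with two unknowns
\[
F\subset V,\quad \dim F=\tfrac12\dim V,\qquad K\subset V^3,\quad\dim K=\dim V,
\]
of weights $\theta\ge0$ and $1$. Put $\kappa=\dim(K\cap F^3)/\dim V$.

\begin{lemma}\label{lem:kronecker}
A solution $(F,K)$ that is semistable for $\theta$ has $\kappa\le(2-\theta)/4$. For every rational $\theta_1\in(0,6/5)$ there is a solution with $\kappa\ge(2-\theta_1)/4$ that is stable for all $\theta\in(0,\theta_1)$.
\end{lemma}

\begin{proof}
The first statement says that $F$ has non-positive excess.

Semistable Kronecker modules $K\subset V^3$ exist for every rational ratio $x=\dim K/\dim V$ with $x^2-3x+1<0$ \cite{Dre87}. So for rational $\theta\in[0,6/5)$ we can take semistable $K_\pm\subset V_\pm^3$ with ratios $1\pm\theta/2$ and $\dim V_+=\dim V_-$. Their direct sum, with $F=V_-$, is semistable for $\theta$ and has $\kappa=(2-\theta)/4$.

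For a fixed $V$, the solutions with $\kappa\ge(2-\theta_1)/4$ form a bundle of Schubert varieties over a Grassmannian, which is irreducible. If $\dim V$ is sufficiently divisible, this variety contains points that are semistable for $0$ and points that are semistable for $\theta_1$. So its general point is semistable for both. Take a solution with these three properties and of least dimension.

Suppose that $0\ne V'\ne V$ has excess zero for some $\theta\in(0,\theta_1)$. Then it has excess zero for all $\theta$. So $V'$ and $V/V'$ carry solutions that are semistable for $0$ and $\theta_1$. On one of them $\kappa$ is at least as large as on $V$. This contradicts minimality.
\end{proof}

\begin{definition}
A \emph{two-level group} is a group $G$ with generators $g_1,\dots,g_s$ of \emph{level one} and at most $s$ generators of \emph{level two}, subject to the following. Any two generators of the same level are the images of $\mathsf x,\mathsf y$ under a homomorphism $\mathsf H\to G$, where $p$ satisfies \eqref{eq:p}. The generators of level one generate a normal subgroup. Each level has at least two generators.

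Let $\cR$ be a finite set of rational linear combinations of words in the generators, and let $J$ be a word. An \emph{$\cR$-representation} $\rho$ assigns to the generators unitaries of order dividing $p$ on a non-zero finite-dimensional Hilbert space, in such a way that $\cR$ maps to zero. It need not factor through $G$. Put $\fix(\rho)=\dim\ker(\rho(J)-1)/\dim\rho$.

We say that $(G,\cR,J)$ \emph{realises} $\alpha$ if $\fix(\rho)<\alpha$ for all $\cR$-representations, and $\fix(\rho)$ comes arbitrarily close to $\alpha$ among those that factor through $G$.
\end{definition}

\begin{proposition}[Rigidity]\label{prop:rigid}
Suppose that $(G,\cR,J)$ realises $\alpha$. Then there is a system with the following properties for each $t\in[0,1]$. Every $t$-semistable solution has $\ov<3+\alpha-t$, and the overlaps of $t$-stable solutions come arbitrarily close to this bound.
\end{proposition}

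\begin{proof}
\emph{Step 1: the system.} Besides a zero unknown, we use:
\begin{enumerate}
\item[(i)] the Heisenberg unknowns for the generators of level one;
\item[(ii)] the Heisenberg unknowns for the generators of level two;
\item[(iii)] $F$ and $K$, and an unknown $W_\cR$ of dimension $\dim V$;
\item[(iv)] witnesses of level two for the unknowns in (iii);
\item[(v)] witnesses of level one for the unknowns in (ii), (iii) and (iv).
\end{enumerate}
The elements of $W_\cR$ are tuples of chains with a common start, one along $J$ and one along each word occurring in $\cR$, whose ends satisfy the linear relations in $\cR$. We test once whether the chain along $J$ ends where it starts. We test eight times whether an element of $K$ lies in $F^3$.

To specify the witnesses, we describe the \emph{standard solutions}. Let $\rho$ be an $\cR$-representation on $V_\rho$ that factors through $G$, and let $(F_0,K_0)$ be a solution on $V_0$. Put $V=V_\rho\otimes V_0$, $F=V_\rho\otimes F_0$ and $K=V_\rho\otimes K_0$. Each unknown in (i)--(iii) then has an evident value of the form
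\begin{equation}\label{eq:standard}
W=\{(\rho(k_\omega)y_{\iota(\omega)})_{\omega}: y\in Y\},\qquad Y\in\{V,F,K\}.
\end{equation}
The elements $k_\omega\in G$ and the coordinates $\iota(\omega)$ do not depend on $\rho$ or $V_0$. For every $g\in G$, the tuple $(k_\omega gk_\omega^{-1})_\omega$ preserves $W$.

Now fix a level. For each $\omega_0\in\Omega$ and each generator $g'$ of that level, take $g=k_{\omega_0}^{-1}g'k_{\omega_0}$. Write $k_\omega gk_\omega^{-1}$ as a word $x_\omega$, with $x_{\omega_0}=g'$, and add the witness $W^x$. For level one we use only letters of level one, which normality allows. The witness again has a value of the form \eqref{eq:standard}, so the construction can be repeated.

Put $\theta=(1+t)/2$. Let $\eta_1,\eta_2,\eta_3$ be small positive rationals, and assign total weights as follows.
\[
\begin{array}{c|cc|cc|cc}
&\multicolumn{2}{c|}{\text{level one}}&\multicolumn{2}{c|}{\text{level two}}&&\\
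\text{unknown}&W_i&W_{ij}&W_i&W_{ij}&W_\cR,\ K&F\\\hline
\text{weight}&1&\eta_1&\eta_2&\eta_2\eta_1&\eta_2\eta_3&\eta_2\eta_3\theta
\end{array}
\]
Each witness takes a small constant share of the weight of the unknown it witnesses.

\emph{Step 2: level one.} Consider a $t$-semistable solution. Semistability is given by finitely many rational affine inequalities in $t$. So, increasing $t$ if necessary, we may assume that $t$ is rational. The overlap is upper semi-continuous, so we may also assume that the solution is balanced.

Let $a_i$ and $\delta$ refer to level one, and put $\mathsf m=\sum(a_i-1)$. All the $a_W$ are positive semidefinite. So \eqref{eq:balanced} gives $a_i\le s+1$ when $\eta_1,\eta_2$ are small. By Lemma \ref{lem:witness}(1), every block $b$ of an unknown in (ii)--(iv) satisfies $[u_i,b]=O(\delta)$ for all $i$. By part (2), so does every block in (v). Part (3) now gives $|\langle\mathsf m,a_W\rangle|\le C\delta^2$ for all these unknowns. Pair \eqref{eq:balanced} with the traceless operator $\mathsf m$ and apply Lemma \ref{lem:heisenberg}. We obtain
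\[
0\ge\bigl(\tfrac12-C_1\eta_1-C_2\eta_2\bigr)\delta^2,
\]
where $C_1,C_2$ depend neither on the solution nor on the $\eta_l\le1$. So $\delta=0$ if $\eta_1,\eta_2$ are small.

\emph{Step 3: level two.} The unknowns in (i) now drop out of \eqref{eq:balanced}. By Lemma \ref{lem:witness} with $\delta=0$, each witness in (v) has $a_{W^x}=a_W$, so we can return its weight to $W$. Divide the remaining equation by $\eta_2$. We repeat Step 2 for level two, with the witnesses (iv) and with $\eta_3$ in place of $\eta_2$. The letters of level one in these witnesses contribute no error. Hence $\delta=0$ for level two as well, if $\eta_3$ is small.

Thus every $C_i$ is unitary, and $W_i$ consists of the functions $n\mapsto u_i^nx$. A chain along a word $y$ is then determined by its start $x$, and ends at $y(u)x$. Since $\dim W_\cR=\dim V$, the $u_i$ form an $\cR$-representation $\rho$, and $a_{W_\cR}=1$. The witnesses in (iv) again have $a_{W^x}=a_W$. What remains of \eqref{eq:balanced} says that $(F,K)$ is balanced for $\theta$. By Lemma \ref{lem:kronecker},
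\[
\ov=\fix(\rho)+8\kappa<\alpha+2(2-\theta)=3+\alpha-t .
\]

\emph{Step 4: stable solutions.} Choose an $\cR$-representation $\rho$ of $G$ with $\fix(\rho)$ close to $\alpha$. Passing to a constituent, we may assume it irreducible. Take $(F_0,K_0)$ from Lemma \ref{lem:kronecker}, with $\theta_1$ slightly larger than $\theta$. The standard solution then has overlap close to $3+\alpha-t$.

Let $t'\in[0,1]$ be rational with $(1+t')/2<\theta_1$. Give $V_0$ a metric that is balanced for this weight. Then the standard solution is balanced at $t'$. A direct summand of it is $\rho$-invariant, so it has the form $V_\rho\otimes V_0'$ for a summand $V_0'$ of $(F_0,K_0)$. As $(F_0,K_0)$ is stable, the standard solution does not split, and so it is $t'$-stable. Since excesses are affine in the parameter, it is $t$-stable.
\end{proof}

\part{Construction of Critical Values}\label{part:critical}

\section{Groups and counter machines}

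\begin{theorem}\label{thm:group}
Every left-c.e.\ number $\alpha\in(0,1)$ is realised by some $(G,\cR,J)$.
\end{theorem}

The idea is that a representation splits into pieces labelled by periodic sequences in the letters $1$ and $2$. The word $J$ detects the letter $1$. A block $1^{n_1}2^{n_2}$ can occur only if a machine verifies that $n_1<\alpha(n_1+n_2)$.

\subsection{The ring}
A counter machine has counters $1,\dots,c$ and finitely many states. A non-halting state $q$ is of one of two kinds. An \emph{increment} adds one to a counter $i$ and moves to a state $q'$. A \emph{decrement} subtracts one from counter $i$ and moves to $q'$ if this counter is positive, and otherwise moves to $q''$.

Since $\alpha$ is left-c.e., there is a machine which, started in state $q_0$ with counters $(n_1,n_2,0,\dots,0)$, halts if and only if $n_1<\alpha(n_1+n_2)$ \cite{Min67}. Adding a clock, we may assume that $c\ge3$ and that the counters are unbounded in every non-halting run.

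Let $R$ be the $\F_p$-algebra with generators $a_i,b_i$ for the counters, $\pi_q$ for the states, and $\pi,v,e,\sigma,\hat y,\hat h_1,\dots,\hat h_5,u$. The relations are
\begin{gather}
[a_i,b_j]=[b_i,b_j]=0\quad(i\ne j),\qquad b_iv=0,\notag\\
\pi_{q'}a_i\pi_q=a_i\pi_q,\qquad b_ia_i\pi_q=\pi_q\qquad\text{for each increment},\notag\\
\pi_{q'}b_i\pi_q=b_i\pi_q,\qquad(1-\pi_{q''})(1-a_ib_i)\pi_q=0\qquad\text{for each decrement},\notag\\
b_3\hat y=0,\qquad\pi\hat y=\hat y,\qquad\pi a_3b_1\pi=a_3b_1\pi,\qquad b_3a_3\pi=\pi.\label{eq:nil}
\end{gather}
The number of generators does not depend on $p$, so we can choose $p$ later.

In a quotient ring of $R$, we say that $y$ \emph{represents} $n=(n_1,\dots,n_c)$ if $\prod b_i^{n_i}\,y=v$ and $b_i^{n_i+1}y=0$ for all $i$. For example, $v$ represents $0$. Suppose that $y$ represents $n$. If $b_ia_iy=y$, then $a_iy$ represents $n$ with $n_i$ raised by one. If $n_i>0$, then $b_iy$ represents $n$ with $n_i$ lowered by one.

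\begin{lemma}\label{lem:ring}
Let $\bar R$ be a finite quotient of $R$ in which $v\ne0$.
\begin{enumerate}
\item If $y\in\bar R$ represents $(n_1,n_2,0,\dots,0)$ and $\pi_{q_0}y=y$, then $n_1<\alpha(n_1+n_2)$.
\item $b_1^k\hat y=0$ in $\bar R$ for large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernels of left multiplication by $b_i^k$ on $\bar R$ stabilise for $k\ge\dim\bar R$. So every represented tuple has $n_i<\dim\bar R$. By induction, each configuration $(q,n)$ of the run is represented by some $y'$ with $\pi_qy'=y'$. Hence the run has bounded counters, and so it halts. This proves (1).

Put $z_k=(a_3b_1)^k\hat y$. By \eqref{eq:nil} we have $\pi z_k=z_k$, and so $b_3z_{k+1}=b_1z_k$. Hence $b_3^kz_k=b_1^k\hat y$ and $b_3^{k+1}z_k=0$. For $k\ge\dim\bar R$ this gives (2).
\end{proof}

The Steinberg group $\St_4(R)$ has generators $E_{ij}(r)$ for $1\le i\ne j\le4$ and $r\in R$. They are additive in $r$, and satisfy $[E_{ij}(r),E_{jk}(r')]=E_{ik}(rr')$ for $i\ne k$ and $[E_{ij}(r),E_{kl}(r')]=1$ for $j\ne k$, $i\ne l$. The group is generated by
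\begin{equation}\label{eq:steinberg}
E_{12}(1),\quad E_{23}(1),\quad E_{34}(1),\quad E_{41}(r)\ \text{ for $r=1$ or $r$ a generator of $R$}.
\end{equation}
By a theorem of Krsti\'c and McCool \cite{KM99}, $\St_n$ of a finitely presented ring is finitely presented for $n\ge4$.

\subsection{The models}
For large $l$, let $\xi$ generate $\F_{p^l}^*$ and put $\Theta=\F_{p^l}^3\setminus\{0\}$. Let $h_1,\dots,h_5$ act on $\Theta$ as the elementary matrices
\[
e_{12}(1),\quad e_{23}(1),\quad e_{31}(1),\quad e_{31}(\xi),\quad e_{31}(\xi^{-1}).
\]
These generate all elementary matrices over the Laurent polynomial ring in $\xi$. So there is a word $\gamma$ in the $h_j$, independent of $l$, that acts as $\mathrm{diag}(\xi,\xi,\xi^{-2})$. Call $\gamma^{-1}x$ the successor of $x\in\Theta$.

Each cycle has length $\ell\ge(p^l-1)/2$. Label it cyclically by the block $1^{n_1}2^{n_2}$, where $n_1$ is the largest integer below $\alpha\ell$ and $n_2=\ell-n_1$. The machine halts on $(n_1,n_2)$. For $x\in\Theta$, let $n(x)=(n_1',n_2',0,\dots,0)$, where $n_i'$ counts the letters $i$ from $x$ to the end of its block, inclusive.

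Let $N'$ exceed all counter values in these finitely many runs. Let $M$ be the $\F_p$-vector space whose basis consists of $\Theta$ and of vectors $m_n$ for $n\in\{0,\dots,N'\}^c$. For $x\in\Theta$ define $\varphi_x\colon R\to\End(M)$ as follows. Basis vectors that are not mentioned, or that would leave the range, are sent to zero.
\begin{itemize}
\item $a_i$ and $b_i$ raise and lower the $i$th index of $m_n$.
\item $\pi_q$ fixes $m_n$ if $(q,n)$ occurs in one of the runs. The element $\pi$ fixes $m_n$ if $n_1+n_3<N'$, and $v$ fixes $m_0$.
\item $\sigma$ sends every $m_n$ to $m_0$.
\item For $x'\in\Theta$ we have $\hat yx'=m_{n(x')}$ and $\hat h_jx'=h_j^{-1}x'$, and $ex'=m_0$ if $x'$ has the letter $2$.
\item $um_0=x$.
\end{itemize}
The relations of $R$ hold by inspection. Only the image of $u$ depends on $x$.

Consider the block matrices on $\F_p\oplus M^4\oplus\F_p$, with blocks indexed by $0,1,2,3,4,\infty$, that are upper triangular for the three summands and equal to $1$ on the outer two. They act affinely on $\F_p\oplus M^4$. Let $V_x$ be the space of complex functions on this set that transform under $\F_p$ by a fixed non-trivial character. The group $\St_4(R)$ acts on $V_x$ through $\varphi_x$. So do the two elementary matrices $E_{1\infty}$ and $E_{02}$, whose entries are $m_0$ and the coordinate function $m_0^*$. On $\bigoplus_xV_x$, let $h_j$ carry $V_x$ identically to $V_{h_jx}$.

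This defines the $l$th \emph{model}. Let $G$ be the group generated by these operators on the direct sum of all the models. The generators of level one are \eqref{eq:steinberg} together with $E_{1\infty}$ and $E_{02}$. Those of level two are the $h_j$. The number $s$ does not depend on $p$, so we may now choose $p$ as in \eqref{eq:p}.

Within each level, the generators are elementary matrices, and no two lie in transposed positions. So any two of them generate a quotient of $\mathsf H$. Further,
\begin{equation}\label{eq:conj}
h_jE_{41}(u)h_j^{-1}=E_{41}(\hat h_ju),\qquad[h_j,g]=1\ \text{ for all other generators $g$ of level one}.
\end{equation}
Hence $G$ is a two-level group. It follows from \eqref{eq:conj} that $\gamma E_{ij}(r)\gamma^{-1}=E_{ij}(\tau r)$, where $\tau$ is an endomorphism of $R$ that fixes all generators but $u$. Put $y_n=\tau^n(\hat yu)$ for $n\ge0$.

The word $J(r)=[E_{02},[E_{21}(r),E_{1\infty}]]$ acts on $V_x$ as the scalar $\zeta^{\,m_0^*(\varphi_x(r)m_0)}$, where $\zeta$ is a primitive $p$th root of unity. Put $J=J(eu)$. It acts trivially on $V_x$ exactly when $x$ has the letter $1$. So $\fix$ of the $l$th model tends to $\alpha$ as $l\to\infty$.

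\subsection{Proof of Theorem \ref{thm:group}}
Put $P_1=\frac1p\sum_{k=1}^pJ^k$ and $P_2=1-P_1$. Let $\cR$ consist of the following relations.
\begin{enumerate}
\item[(a)] A finite presentation of $\St_4(R)$ on the generators \eqref{eq:steinberg}, and the relations \eqref{eq:conj}.
\item[(b)] $J^p=1$, and $J$ commutes with the generators of level one.
\item[(c)] $\sum_{k=1}^pJ(v)^k=0$ and $E_{12}(\sigma y_0-v)=1$.
\item[(d)] $P_i\cdot\gamma P_j\gamma^{-1}\cdot(E_{12}(r)-1)=0$ for $i,j\in\{1,2\}$ and
\[
r\in\begin{cases}\{y_0-a_iy_1,\ b_iy_0-y_1\}&\text{if }(i,j)\ne(2,1),\\
\{y_0-a_2v,\ b_2y_0-v,\ \pi_{q_0}y_1-y_1\}&\text{if }(i,j)=(2,1).\end{cases}
\]
\end{enumerate}
These hold in every model. For (d), note that $\varphi_x(y_0)$ sends $m_0$ to $m_{n(x)}$, that $\varphi_x(y_1)$ does the same for the successor of $x$, and that $(i,j)=(2,1)$ marks the end of a block.

Now let $\rho$ be any $\cR$-representation. By (a) and (b), the operators $\gamma^nJ\gamma^{-n}$ are central in the group generated by level one. For $\beta\in\{1,2\}^\Z$, let $V_\beta$ be the intersection of the images of the projections $\gamma^nP_{\beta_n}\gamma^{-n}$. The representation is the direct sum of finitely many non-zero $V_\beta$, and $\gamma$ permutes them by the shift. So each $\beta$ that occurs is periodic, and $\fix(\rho)$ is an average of the densities of the letter $1$ in these sequences. It suffices to show that each density is less than $\alpha$.

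Fix $V_\beta\ne0$, and let $\mathfrak a$ be the set of $r\in R$ such that $E_{12}(r)$ acts trivially on $V_\beta$. By the Steinberg relations, $\mathfrak a$ is a two-sided ideal, and any other $E_{ij}$ defines the same ideal. The additive group of $\bar R=R/\mathfrak a$ has exponent $p$ and embeds in $\mathrm U(V_\beta)$, so it is finite. By (c) we have $v\ne0$ in $\bar R$. Conjugating (c) and (d) by $\gamma^n$ shows the following in $\bar R$, for all $n\ge0$. First, $\sigma y_n=v$. Second, the elements listed in (d) for $(i,j)=(\beta_n,\beta_{n+1})$ vanish, with $y_n,y_{n+1}$ in place of $y_0,y_1$.

If $\beta$ were constant equal to $1$, then $y_k=b_1^k\hat yu$ would vanish for large $k$ by Lemma \ref{lem:ring}(2). This contradicts $\sigma y_k=v$. If $\beta$ is constant equal to $2$, the density is zero. Otherwise $\beta$ is a periodic succession of maximal blocks $1^{n_1}2^{n_2}$. Consider one that begins at a position $n\ge1$. Going backwards from its end, we see that $y_n$ represents $(n_1,n_2,0,\dots,0)$. The end of the previous block gives $\pi_{q_0}y_n=y_n$. By Lemma \ref{lem:ring}(1), $n_1<\alpha(n_1+n_2)$. So the density is less than $\alpha$.\qed

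\section{Proofs of the main theorems}

\begin{theorem}[Uncomputable sharp bounds]\label{thm:bound}
Let $\alpha\in(0,1)$ be left-c.e. There are a smooth projective rational threefold $X$ over $\Q$, rational ample classes $H_0,H_1$, a type $v$ and an integer $N\ge1$ such that
\[
e_{H_t}(v_1,v_2)=v_3+(\alpha-t)/N\qquad\text{for all }t\in[0,1].
\]
The supremum is approached by stable sheaves and is not attained.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:group}, Proposition \ref{prop:rigid} and Proposition \ref{prop:incidence}. We get an incidence system whose $t$-semistable solutions have dimension divisible by $N$ and overlap less than $(3+\alpha-t)/N$. Its $t$-stable solutions approach this bound. Now apply Theorem \ref{thm:threefold} and put $v_3=c+3/N$.
\end{proof}

\begin{theorem}[Classification of critical values]\label{thm:main}
In the situation of Theorem \ref{thm:bound}, there is an $H_t$-stable sheaf of type $v$ if $t<\alpha$, and there is no $H_t$-semistable sheaf of type $v$ if $t\ge\alpha$. Conversely, every critical value on a projective manifold defined over $\overline{\Q}$ is left-c.e.
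\end{theorem}

\begin{proof}
For $t\ge\alpha$ the statement follows from Theorem \ref{thm:bound}, since the supremum is not attained. For $t<\alpha$, take a $t$-stable solution with $\ov\ge3/N$. Its dimension $r$ is divisible by $N$, so $n=r(\ov-3/N)$ is a non-negative integer. Apply Theorem \ref{thm:threefold}(2).

For the converse it suffices to enumerate the rational $t$ for which a semistable sheaf of type $v$ exists. We use the Mehta--Ramanathan theorem \cite[Theorem 7.2.1]{HL10} and Faltings' criterion \cite{Fal93}. Together they say that a torsion-free sheaf $E$ is $H_t$-semistable if and only if the following exist:
\begin{itemize}
\item a smooth complete intersection curve $C$ of divisors in multiples of $H_t$, along which $E$ is locally free;
\item a non-zero vector bundle $F$ on $C$ with $H^0(E|_C\otimes F)=H^1(E|_C\otimes F)=0$.
\end{itemize}
If such a triple $(E,C,F)$ exists over $\C$, then by specialisation one exists over $\overline{\Q}$. Triples over $\overline{\Q}$ can be listed, and the conditions can be checked by computing with graded modules. The type of $E$ is checked through Euler characteristics against a fixed basis of the numerical Grothendieck group.
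\end{proof}

\begin{remark}
The threefold depends on $\alpha$ and has very large Picard number. The sheaves of type $v$ are singular along the curve $\Gamma$, and their second Chern character is extremal for Proposition \ref{prop:bogomolov}. Our arguments use this equality. So they do not describe the closure of the set of all types of stable sheaves, which is the set relevant to Bridgeland stability. It would be interesting to know whether that closure can also be uncomputable.
\end{remark}

\begin{thebibliography}{GRT19b}

\bibitem[BMT14]{BMT14} A.~Bayer, E.~Macr\`i and Y.~Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014).

\bibitem[CH21]{CH21} I.~Coskun and J.~Huizenga, \emph{Existence of semistable sheaves on Hirzebruch surfaces}, Adv. Math. \textbf{381} (2021), \texttt{arXiv:1907.06739}.

\bibitem[DJ02]{DJ02} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002).

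\bibitem[DLP85]{DLP85} J.-M.~Dr\'ezet and J.~Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985).

\bibitem[Dr\'e87]{Dre87} J.-M.~Dr\'ezet, \emph{Fibr\'es exceptionnels et vari\'et\'es de modules de faisceaux semi-stables sur $\PP_2(\C)$}, J. Reine Angew. Math. \textbf{380} (1987).

\bibitem[EJ10]{EJ10} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), \texttt{arXiv:0809.4095}.

\bibitem[Fal93]{Fal93} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem[GRT19a]{GRT19a} D.~Greb, J.~Ross and M.~Toma, \emph{Semi-continuity of stability for sheaves and variation of Gieseker moduli spaces}, J. Reine Angew. Math. \textbf{749} (2019).

\bibitem[GRT19b]{GRT19b} D.~Greb, J.~Ross and M.~Toma, \emph{A master space for moduli spaces of Gieseker-stable sheaves}, Transform. Groups \textbf{24} (2019).

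\bibitem[GT17]{GT17} D.~Greb and M.~Toma, \emph{Compact moduli spaces for slope-semistable sheaves}, Algebr. Geom. \textbf{4} (2017).

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge University Press, 2010.

\bibitem[HM10]{HM10} M.~Hochman and T.~Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. \textbf{171} (2010).

\bibitem[Hu05]{Hu05} Y.~Hu, \emph{Stable configurations of linear subspaces and quotient coherent sheaves}, Q. J. Pure Appl. Math. \textbf{1} (2005).

\bibitem[Kas11]{Kas11} M.~Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. \textbf{5} (2011), \texttt{arXiv:0911.1983}.

\bibitem[Kly90]{Kly90} A.~Klyachko, \emph{Equivariant bundles on toral varieties}, Math. USSR-Izv. \textbf{35} (1990).

\bibitem[KM99]{KM99} S.~Krsti\'c and J.~McCool, \emph{Presenting $\mathrm{GL}_n(k\langle T\rangle)$}, J. Pure Appl. Algebra \textbf{141} (1999).

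\bibitem[KN79]{KN79} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem[KS95]{KS95} O.~Kharlampovich and M.~Sapir, \emph{Algorithmic problems in varieties}, Internat. J. Algebra Comput. \textbf{5} (1995).

\bibitem[KY22]{KY22} L.~K\"uhne and G.~Yashfe, \emph{Representability of matroids by $c$-arrangements is undecidable}, Israel J. Math. \textbf{252} (2022).

\bibitem[Lan04]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[LLPZ26]{LLPZ26} C.~Li, Z.~Liu, A.~Perry and X.~Zhao, \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius}, preprint, \texttt{arXiv:2610.18595}, 2026.

\bibitem[Min67]{Min67} M.~Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[Pay08]{Pay08} S.~Payne, \emph{Moduli of toric vector bundles}, Compos. Math. \textbf{144} (2008).

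\bibitem[Sch00]{Sch00} A.~Schmitt, \emph{Walls for Gieseker semistability and the Mumford--Thaddeus principle for moduli spaces of sheaves over higher dimensional bases}, Comment. Math. Helv. \textbf{75} (2000).

\end{thebibliography}
\end{document}
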